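\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\tp}{^{\mathrm{T}}}

\begin{document}

\title[Complete pivoting on Sylvester matrices]
{Complete pivoting on Sylvester Hadamard matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the rows and columns of the Sylvester Hadamard matrix of any
sufficiently large order $n=2^k$ can be permuted so that the result is
completely pivoted and has growth factor $n^{\Omega(\log n)}$. Cryer's
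conjecture that a Hadamard matrix of order $n$ has growth factor $n$ therefore
fails within the Sylvester class itself. Up to the constant in the exponent,
the growth obtained by breaking ties in this one matrix is the largest possible
for any real matrix.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

A step of Gaussian elimination with {\em complete pivoting} consists of
\begin{itemize}
\item choosing an entry of largest absolute value, called the {\em pivot},
\item subtracting multiples of its row so as to clear its column, and
\item discarding that row and that column.
\end{itemize}
An invertible matrix is {\em completely pivoted} if the pivots can be taken in
order down the diagonal. Its {\em growth factor} is then
$g=\max_t|p_t|/|p_1|$, where $p_1,p_2,\ldots$ are the pivots. This quantity
governs the classical error bounds for elimination.

Wilkinson~\cite{Wil61} proved that $g\le n^{O(\log n)}$ in order $n$, and
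Bisain, Edelman, and Urschel~\cite{BEU25} improved the constant in the
exponent. Cryer~\cite{Cry68} conjectured that $g\le n$ for real matrices, with
equality exactly for Hadamard matrices. The inequality was refuted in order 13
by Gould~\cite{Gou91} and Edelman~\cite{Ede92}. Recently Shah and
Urschel~\cite{SU26} showed that the maximum growth factor over all matrices is
quasi-polynomial in $n$.

The assertion that a completely pivoted Hadamard matrix has $g=n$ survived these
developments. The last pivot of such a matrix is $\pm n$, so the question is
whether an earlier pivot can be larger. The difficulty lies in the many ties,
which allow one matrix to have several pivot patterns. Edelman and
Mascarenhas~\cite{EM95} proved the assertion in order 12, and Kravvaritis and
Mitrouli~\cite{KM09} proved it in order 16. For related work
see~\cite{DP88,EF98,Pec24}.

The main evidence in large orders has come from the {\em Sylvester matrices}
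\begin{equation}\label{sylv}
S_0=\begin{bmatrix}1\end{bmatrix},\qquad
S_k=\begin{bmatrix}S_{k-1}&S_{k-1}\\S_{k-1}&-S_{k-1}\end{bmatrix}.
\end{equation}
In the order shown, $S_k$ is completely pivoted with growth factor $2^k$; see
Day and Peterson~\cite{DP88}. The conjecture is indeed sometimes described as
settled for the Sylvester class~\cite{KM09}. The statement about the natural
order does not, however, extend to other orderings.

\begin{theo}\label{theo:main}
There is a constant $c>0$ such that, for every sufficiently large $k$, the rows
and columns of $S_k$ can be permuted to give a completely pivoted matrix with
growth factor at least $2^{ck^2}$.
\end{theo}

With Wilkinson's bound, this shows that the largest growth factor of a permuted
Sylvester matrix of order $n$ is $n^{\Theta(\log n)}$. Edelman and
Urschel~\cite{EU24} showed that large growth can be transferred to matrices with
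entries restricted to two values, by choosing those entries suitably. Here
there are no entries to choose. The matrix is fixed, and all of its rows and
columns compete at every step. Our only freedom is in breaking ties.

We make no attempt to optimize constants. The proof requires very large $k$,
and does not identify the smallest order in which the conjecture fails.

\section{Overview of the construction}

Write $|A|$ for the largest absolute value of an entry of a matrix or vector,
$\|A\|$ for the spectral norm, and $A_t$ for the leading $t\times t$ block.
If the first $t$ pivots lie in rows $\mathcal R$ and columns $\mathcal C$, the
{\em reduced matrix} is
\begin{equation}\label{reduced}
A^{(t)}(x,y)=A(x,y)-A[x,\mathcal C]\,A[\mathcal R,\mathcal C]^{-1}A[\mathcal R,y].
\end{equation}
It vanishes on the rows and columns already used, which we omit when convenient.
The next pivot $p_{t+1}$ is {\em legal} if $|p_{t+1}|=|A^{(t)}|$. In an
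invertible matrix every sequence of legal pivots can be continued to the end.
So it suffices to find a legal sequence in $S_k$ that reaches one large pivot.

Our sequence has two parts. In the first, the pivot block is a smaller
Sylvester matrix in its natural order. Each of its rows and columns has many
copies in $S_k$. Switching from one copy to another changes signs outside the
pivot block while leaving the block itself alone. In Section~\ref{sect:ties} we
use these switches to place a large multiple of a prescribed matrix $F$ in the
reduced matrix.

In the second part we follow the elimination of $F$. Two things could
interfere. The small entries elsewhere in the reduced matrix might grow faster
than the pivots, and each pivot has near copies that might slightly exceed it.
In Section~\ref{sect:model} we construct a matrix $F$ with large growth for which
neither happens. Section~\ref{sect:application} joins the two parts.

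We use two standard estimates. The first is Hoeffding's
inequality~\cite[Theorems 2 and 4]{Hoe63}. Let $X$ be a sum of independent
variables $X_i$ of mean zero, where $|X_i|\le b_i$ and $\sum b_i^2\le b^2$.
Alternatively, let $X$ be the deviation from its mean of the sum of a sample of
size at most $n$, drawn without replacement from numbers bounded in absolute
value by $b/\sqrt n$. In either case, for $m>1$,
\begin{equation}\label{hoeffding}
\Pr\bigl(|X|>4b\sqrt{\ln m}\bigr)\le 2m^{-8}.
\end{equation}
The second is Weil's bound for Kloosterman sums~\cite[Theorem 5.45]{LN97}. If
$\psi$ is a nontrivial additive character of $\GF(Q)$ and $(a,b)\ne(0,0)$, then
\begin{equation}\label{weil}
\Bigl|\sum_{\tau\ne0}\psi(a/\tau+b\tau)\Bigr|\le2\sqrt Q.
\end{equation}

\section{Ties in the Sylvester matrix}\label{sect:ties}

\subsection{The natural order}
Let $\omega(t)=2^w$, where $w$ is the number of 1s in the binary expansion of
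$t$. For vectors $f,g$ of length $2^k$ and $0\le t<2^k$, put
\[
T_t(f,g)=f_{[t]}\tp\,\bigl((S_k)_t\bigr)^{-1}g_{[t]},
\]
where $f_{[t]}$ consists of the first $t$ entries of $f$. This form is
symmetric, and $T_0=0$.

\begin{propo}\label{propo:natural}
The pivots of $S_k$ in the natural order satisfy $|p_{t+1}|=\omega(t)$.
Moreover
\begin{align}
|T_t(f,g)|&\le(\omega(t)-1)\,|f| &&\text{if $g$ is a column of $S_k$,}
\label{onesided}\\
|T_t(f,g)|&\le2^{k/2}(\omega(t)-1)\,|f|\,|g| &&\text{for all $g$.}
\label{twosided}
\end{align}
\end{propo}

\begin{proof}
We use induction on $k$. Split $f$ and $g$ into halves $f^0,f^1$ and $g^0,g^1$.
If $t<2^{k-1}$, only the first halves are involved. Otherwise write
$t=2^{k-1}+t'$, so that $\omega(t)=2\omega(t')$. Eliminating the first block
of~(\ref{sylv}) leaves $-2S_{k-1}$. This gives the pivots, and also
\[
T_t(f,g)=(f^0)\tp S_{k-1}^{-1}g^0
-2T_{t'}\Bigl(\frac{f^1-f^0}2,\frac{g^1-g^0}2\Bigr).
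\]
The first term is bounded by $2^{k/2}|f||g|$. If $g$ is a column of $S_k$, then
$g^0$ is a column of $S_{k-1}$, the first term is an entry of $f$, and
$(g^1-g^0)/2$ is $0$ or $-g^0$. Both bounds follow because
$1+2(\omega(t')-1)=\omega(t)-1$.
\end{proof}

\subsection{Switching pivot rows and columns}
Let $N\ge2$ and $Q=2^q\ge2N^2$ be powers of 2. Let $\FF=\GF(Q)$, let
$\psi(z)=(-1)^{\Tr z}$, and adopt the convention $z/0=0$. Let $V$ be the space
of binary vectors of length $\log_2(2N)$. Consider the matrix whose rows
$(r,u,x,e)$ and columns $(s,v,z,y)$ are indexed by
$\FF^2\times\FF^2\times\FF\times V$, and whose entries are
\begin{equation}\label{big}
\psi(r\cdot s+u\cdot v+xz)\,(-1)^{e\cdot y}.
\end{equation}
The exponent is a nondegenerate bilinear form over $\GF(2)$, so this is the
Sylvester matrix of order $2NQ^5$, up to permutations.

Let $\Delta\subset\FF$ be the preimage of $\{000,100,010,001\}$ under a
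surjective linear map $\FF\to\GF(2)^3$. Define $B(s)=0$ if $s_2\in\Delta$, and
$B(s)=s_1s_2$ otherwise. For $x\ne0$ put
\[
\theta_x(r)=Q^{-2}\sum_{s\in\FF^2}\psi\bigl(r\cdot s+xB(s)\bigr).
\]
Sum first over $s_1$. If $r_1\ne0$, at most one $s_2$ contributes, and
$|\theta_x(r)|\le1/Q$. If $r_1=0$, we get
$Q^{-1}\sum_{s_2\in\Delta}\psi(r_2s_2)$. Hence
\begin{equation}\label{theta}
\theta_x(0)=\tfrac12,\qquad |\theta_x(r)|\le\tfrac14\quad\text{for }r\ne0.
\end{equation}

List the values of $r$ and of $u$ in binary order with respect to a basis of
$\FF^2$ over $\GF(2)$. List those of $s$ and $v$ in binary order with respect to
the dual basis. Let $r_*$ be the last value of $r$. Given any function
$b:\FF^2\to V$, take as pivot rows and pivot columns
\begin{equation}\label{pivots}
\begin{aligned}
&(r,u,0,0)\quad\text{for }r\ne r_*,\qquad (r_*,u,0,b(u)),\\
&(s,v,B(s)+v_2/v_1,0),
\end{aligned}
\end{equation}
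ordered lexicographically by $(r,u)$ and by $(s,v)$. Whatever $b$ is, the pivot
block is $S\otimes S=S_{4q}$, where $S=S_{2q}$.

The restriction of an arbitrary row $(r,u,x,e)$ to the pivot columns is
$f=f_1\otimes f_2$, where
\[
f_1(s')=\psi\bigl(r\cdot s'+xB(s')\bigr),\qquad
f_2(v')=\psi(u\cdot v'+xv'_2/v'_1).
\]
The restriction of an arbitrary column $(s,v,z,y)$ to the pivot rows is
$g=g_1\otimes g_2+\delta_*\otimes h$. Here $g_1$ and $g_2$ are columns $s$ and
$v$ of $S$, the vector $\delta_*$ is the last unit vector, and
\[
h(u')=\psi(r_*\cdot s+u'\cdot v)\bigl((-1)^{b(u')\cdot y}-1\bigr).
\]
Note that $f_1\tp S^{-1}\delta_*=\theta_x(r+r_*)$ when $x\ne0$.

\begin{propo}\label{propo:legal}
For every function $b$, the $Q^4$ pivots~(\ref{pivots}) are legal.
\end{propo}

\begin{proof}
After $t<Q^4$ steps the reduced entry is $\pm1-T_t(f,g)$, and the next pivot is
$\pm\omega(t)$. It suffices to show that $|T_t(f,g)|\le\omega(t)-1$. If $x=0$,
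then $f$ is a column of $S_{4q}$. If $t\le Q^4-Q^2$, then $g$ agrees with a
column of $S_{4q}$ in its first $t$ entries. In both cases~(\ref{onesided})
applies.

Now let $x\ne0$ and $t=Q^4-Q^2+t'$, so that $\omega(t)=Q^2\omega(t')$. Write
$\theta=\theta_x(r+r_*)$. The last pivot of $S$ is $Q^2$. Eliminating its other
pivots reduces $f_1$ to the single entry $Q^2f_1\tp S^{-1}\delta_*=Q^2\theta$,
and reduces $g_1$ to $Q^2\iota$, where
$\iota=\delta_*\tp S^{-1}g_1\in\{0,1\}$. Block elimination in $S\otimes S$
therefore gives
\[
T_t(f,g)=\bigl(f_1\tp S^{-1}g_1-Q^2\theta\iota\bigr)\,f_2\tp S^{-1}g_2
+\theta\,T_{t'}\bigl(f_2,\;Q^2\iota g_2+h\bigr).
\]
Both $f_1\tp S^{-1}g_1$ and $f_2\tp S^{-1}g_2$ equal $\pm1$. Also
$|\theta|\le1/2$ and $|h|\le2$. By Proposition~\ref{propo:natural},
\[
|T_t(f,g)|\le1+\tfrac12Q^2+\tfrac12Q^2(\omega(t')-1)+Q\,\omega(t')
\le Q^2\omega(t')-1,
\]
since $Q\ge8$.
\end{proof}

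\subsection{Prescribing the reduced matrix}
We now choose $b$.

\begin{propo}\label{propo:plant}
Let $F$ be an $N\times N$ matrix with $|F|\le1$. Let $\lambda\ge1$ be such that
$12N^2\lambda<Q$ and all entries of $\lambda F$ are integer multiples of $N$.
Then $b$ can be chosen so that the following holds for the matrix $Z$ left by
the pivots~(\ref{pivots}), after some of its columns are negated.

Each row $R$ has a {\em type} $i(R)\in\{1,\ldots,N\}$ and a {\em weight}
$\kappa(R)$, with $\kappa(R)=1$ or $|\kappa(R)|\le1/2$. Each column $C$ has a
type $j(C)$ and a weight $\kappa(C)\in\{0,1\}$. For each $i$ there are a
distinguished row $R_i$ and column $C_i$ of type $i$ and weight 1. The error
\[
E(R,C)=Z(R,C)-\kappa(R)\kappa(C)\,\lambda F_{i(R)j(C)}
\]
has these properties.
\begin{enumerate}
\item $|E|\le\nu:=5N\sqrt{Q\ln Q}$, and $E(R_i,C_j)=0$ for all $i,j$.
\item If $R$ and $C$ have weight 1, then $E(R,C)\in\{0,-2,-4\}$.
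\item If $R$ has weight 1, then either $E(R,C_j)\ne0$ for at least $N/2$ values
of $j$, or $E(R,C_j)=0$ for all $j$. In the latter case we call $R$
{\em clean}. The same holds for columns.
\item If $R$ and $C$ are both clean, then $E(R,C)=0$.
\end{enumerate}
\end{propo}

\begin{proof}
The reduced entry is~(\ref{big}) minus $f\tp S_{4q}^{-1}g$. If $x=0$, its
absolute value is at most 2. Assume $x\ne0$. Then $f_2$ is a bent function of the
kind studied by McFarland~\cite{McF73} and Dillon~\cite{Dil74}. Summing first
over $v'_2$ gives its Fourier transform,
\[
Q^{-2}\sum_{v'}f_2(v')\psi(\alpha v'_1+\tau v'_2)
=Q^{-1}\psi\Bigl(\frac{x(\alpha+u_1)}{\tau+u_2}\Bigr).
\]
Multiply column $(s,v,z,y)$ by $\psi(r_*\cdot s)$. From the expressions for $f$
and $g$ we obtain
\begin{multline}\label{Z}
Z=\psi\bigl((r+r_*)\cdot s+u\cdot v\bigr)
\Bigl[\psi(xz)(-1)^{e\cdot y}-\psi\bigl(xB(s)+xv_2/v_1\bigr)\Bigr]\\
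-\theta_x(r+r_*)\,\Phi,
\end{multline}
where
\[
\Phi=Q^{-1}\sum_{\alpha,\tau\in\FF}
\psi\Bigl(\frac{x(\alpha+u_1)}{\tau+u_2}+v_1\alpha+v_2\tau\Bigr)
\bigl((-1)^{b(\alpha,\tau)\cdot y}-1\bigr).
\]

Let $\{\xi_1,\ldots,\xi_N\}$ be an affine $\GF(2)$-subspace of $\FF$ consisting
of elements of trace 1. Let $\{y_1,\ldots,y_N\}$ be an affine hyperplane of $V$
that misses 0. Define $\phi_i(y_j)=4-2\lambda F_{ij}$, and $\phi_i(y)=0$ for
the other $y\in V$. For $\beta\in V$ put
\[
c_{i\beta}=-\frac1N\sum_{y\in V}\phi_i(y)(-1)^{\beta\cdot y}.
\]
Since $\sum_j(-1)^{\beta\cdot y_j}\in\{0,\pm N\}$, these are integers, and
$|c_{i\beta}|\le6\lambda$. Since $\phi_i(0)=0$, Fourier inversion gives
\begin{equation}\label{inversion}
\phi_i(y)=\sum_{\beta:\ \beta\cdot y=1}c_{i\beta}.
\end{equation}
Choose disjoint sets $\Omega_{i\beta}\subset\FF\setminus\{0\}$ of sizes
$|c_{i\beta}|$, uniformly at random. There is room because $12N^2\lambda<Q$.
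By~(\ref{hoeffding}), (\ref{weil}), and a union bound over at most $2N^2Q^2$
events, we may fix a choice for which
\begin{equation}\label{incomplete}
\Bigl|\sum_{\tau\in\Omega_{i\beta}}\psi(a/\tau+a'\tau)\Bigr|\le6\sqrt{Q\ln Q}
\quad\text{for all $i,\beta$ and }(a,a')\ne(0,0).
\end{equation}
Write $c_{i\beta}=(-1)^{\epsilon_{i\beta}}|c_{i\beta}|$ with
$\epsilon_{i\beta}\in\GF(2)$, and define
\[
b(\alpha,\tau)=\bigl(\Tr(\xi_i\alpha/\tau)+\epsilon_{i\beta}\bigr)\beta
\quad\text{for }\tau\in\Omega_{i\beta}.
\]
For all other $\tau$ let $b(\alpha,\tau)=0$.

The only $\tau$ that contribute to $\Phi$ lie in sets $\Omega_{i\beta}$ with
$\beta\cdot y=1$. After summing over $\alpha$, such a $\tau$ contributes
$\psi\bigl(xu_1/(\tau+u_2)+v_2\tau\bigr)$ times
\[
(-1)^{\epsilon_{i\beta}}\,\mathbf 1\Bigl[\frac{x}{\tau+u_2}+\frac{\xi_i}{\tau}=v_1\Bigr]
-\mathbf 1\Bigl[\frac{x}{\tau+u_2}=v_1\Bigr].
\]
Suppose that $(u_2,v_1)\ne(0,0)$. The second equation has at most one solution.
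For each $i$, a solution of the first is either $u_2$ or a root of the nonzero
polynomial $v_1\tau(\tau+u_2)+x\tau+\xi_i(\tau+u_2)$. Thus $|\Phi|\le3N+1$.

Suppose instead that $u_2=v_1=0$. The second equation has no nonzero solution,
and the first says that $x=\xi_i$. So $\Phi=0$ unless $x$ is one of the $\xi_i$.
If $x=\xi_i$ and $(u_1,v_2)\ne(0,0)$, then $|\Phi|\le6N\sqrt{Q\ln Q}$
by~(\ref{incomplete}). If $x=\xi_i$ and $u=v=0$, then $\Phi=\phi_i(y)$
by~(\ref{inversion}).

Give the row $(r,0,\xi_i,e)$ type $i$ and weight $2\theta_{\xi_i}(r+r_*)$. Give
the column $(s,0,z,y_j)$ type $j$ and weight 1. All other rows and columns
receive weight 0 and an arbitrary type. By~(\ref{theta}) the weights are as
required, and the rows of weight 1 are $(r_*,0,\xi_i,e)$. The bound $|E|\le\nu$
follows from~(\ref{Z}) and the cases just considered.

For a row and column of weight 1, equation~(\ref{Z}) and $\psi(\xi_i)=-1$ give
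\begin{equation}\label{error}
E=\bigl[\psi(\xi_iz)(-1)^{e\cdot y_j}-1\bigr]
+\bigl[\psi\bigl(\xi_i(B(s)+1)\bigr)-1\bigr].
\end{equation}
This proves (2). Choose $s_\circ$ with $B(s_\circ)=1$, and set
$R_i=(r_*,0,\xi_i,0)$ and $C_j=(s_\circ,0,0,y_j)$. Then $E(R_i,C_j)=0$. A row of
weight 1 is clean exactly when $e\cdot y_j=0$ for all $j$. A column of weight 1
is clean exactly when $\Tr(\xi_iz)=\Tr(\xi_i(B(s)+1))=0$ for all $i$. This
gives (4). Finally, a linear function that does not vanish identically on a
binary affine subspace is nonzero on at least half of it. The two brackets
in~(\ref{error}) cannot cancel, so (3) follows.
\end{proof}

\section{Model matrices}\label{sect:model}

First we construct well-conditioned matrices with large growth. Next we give
them small denominators. Last we protect their pivots from errors of the kind
described in Proposition~\ref{propo:plant}. Throughout this section $m$ is a
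sufficiently large power of 2.

\subsection{Large growth with a small inverse}
Quasi-polynomial growth for general matrices is due to Shah and
Urschel~\cite{SU26}. We need a polynomial bound on the inverse as well, so we
give a complete construction.

\begin{propo}\label{propo:ramp}
Let $G=m^{1/6}$. There is a completely pivoted matrix $P$ of order $2m$ with
$|P|=1$, all pivots at least 1, $P^{(m)}=GI_m$, and $\|P^{-1}\|\le m^2$.
\end{propo}

\begin{proof}
Number rows and columns from 0. Define $\rho$ by $(1+\rho)^m=G$, so that
$\rho\le(\ln m)/m$, and let $d_i=(1+\rho)^{\min(i,m)}$. Let $\Xi$ have
independent random signs $\zeta_{is}$ in the positions $s<\min(i,m)$, and zeros
elsewhere. Put
\[
P=L\diag(d_i)\,U,\qquad L=I+\sqrt\rho\,\Xi,\qquad U=I-\sqrt\rho\,\Xi\tp.
\]
Then $P^{(t)}$ is the sum over $s\ge t$ of $d_s$ times the product of column
$s$ of $L$ and row $s$ of $U$. In particular $P^{(m)}=GI_m$. For $t\le m$ and
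$i\ge t$, diagonal entry $i$ of $P^{(t)}$ is
\[
d_i-\rho\sum_{t\le s<\min(i,m)}d_s=d_t.
\]
An off-diagonal entry $(i,j)$ has absolute value at most
\[
\sqrt\rho\,G+\rho\Bigl|\sum_{t\le s<\min(i,j,m)}d_s\zeta_{is}\zeta_{js}\Bigr|.
\]
By~(\ref{hoeffding}), with probability $1-o(1)$ all of these are at most
$\sqrt\rho\,G+4\rho G\sqrt{m\ln m}$, which is less than 1.

The rows $z_i$ of $L^{-1}$ satisfy $z_i=e_i-\sqrt\rho\sum_s\zeta_{is}z_s$, where
$e_i$ is a unit vector. The signs $\zeta_{is}$ are independent of the earlier
rows, so induction shows that $\|z_i\|^2$ has expectation $d_i\le G$. By
Markov's inequality, $\|L^{-1}\|^2\le8mG$ with probability at least $3/4$. The
same holds for $U$. Hence some choice of signs satisfies all the bounds, and
then $\|P^{-1}\|\le8mG\le m^2$.
\end{proof}

\begin{propo}\label{propo:amplify}
Let $T$ be completely pivoted of order $m$, with $|T|=1$ and
$\|T^{-1}\|\le m^6$. Then there is a completely pivoted matrix $T'$ of order
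$4m$ with $|T'|=1$, $\|T'^{-1}\|\le m^6$, and $g(T')\ge m^{1/7}g(T)$.
\end{propo}

\begin{proof}
Take a singular value decomposition $T=U\Sigma W\tp$. Column $j$ of
$\Sigma^{1/2}W\tp$ has squared length
\[
(W\Sigma W\tp)_{jj}\le\bigl((T\tp T)_{jj}\bigr)^{1/2}\le\sqrt m,
\]
and the rows of $U\Sigma^{1/2}$ satisfy the same bound. Let $O$ be $m^{-1/2}$
times a Hadamard matrix of order $m$ whose columns have been negated at random.
Put $X_0=O\Sigma^{1/2}W\tp$ and $Y_0=U\Sigma^{1/2}O\tp$. Then $Y_0X_0=T$, and
both factors have inverses of norm at most $m^3$. By~(\ref{hoeffding}) we may
fix the signs so that
\[
|X_0|,\ |Y_0|\le4m^{-1/4}\sqrt{\ln m}.
\]
Now permute the rows of $O$ at random. By~(\ref{hoeffding}) for sampling without
replacement, we may fix the order so that, for all $i,j,t$,
\begin{equation}\label{partial}
\Bigl|\sum_{s\le t}(Y_0)_{is}(X_0)_{sj}\Bigr|\le1+64(\ln m)^{3/2}\le(\ln m)^2.
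\end{equation}

Let $X=(G/\ln m)X_0$ and $Y=-(G/\ln m)Y_0$, so that $|X|,|Y|\le1$. Let $K$
consist of the last $m$ columns of $I_{2m}$, and set
\[
M=\begin{bmatrix}P&KX\\YK\tp&0\end{bmatrix}.
\]
The first $m$ steps affect only $P$, and are legal. They leave
$\left[\begin{smallmatrix}GI&X\\Y&0\end{smallmatrix}\right]$. The next $m$
pivots equal $G$, and are legal by~(\ref{partial}). They leave $\gamma T$, where
$\gamma=G/(\ln m)^2\ge m^{1/7}$. Thus $M$ is completely pivoted and
$g(M)\ge\gamma g(T)$.

Since $K\tp P^{-1}K=I/G$, the block inversion formula gives
\[
M^{-1}=\begin{bmatrix}
P^{-1}-GP^{-1}KK\tp P^{-1}&GP^{-1}KY^{-1}\\
GX^{-1}K\tp P^{-1}&\gamma^{-1}T^{-1}
\end{bmatrix}.
\]
Its norm is at most $m^2+m^{25/6}+2m^5\ln m+m^{6-1/7}\le m^6$. Take
$T'=I_m\oplus M$.
\end{proof}

Starting from an identity matrix of fixed large order $m_0$, we obtain the
following.

\begin{coro}\label{coro:growth}
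For every $j\ge0$ there is a completely pivoted matrix $M$ of order $m=4^jm_0$
with $|M|=1$, $\|M^{-1}\|\le m^6$, and $g(M)\ge2^{j(j-1)/7}$.
\end{coro}

We record why a small inverse is useful. Let $F$ be completely pivoted, with
order and $\|F^{-1}\|$ both at most $\Lambda$. Partition $H=F^{-1}$ after $t-1$
rows and columns. Then $F^{(t-1)}=H_{22}^{-1}$ and
$F_{t-1}^{-1}=H_{11}-H_{12}F^{(t-1)}H_{21}$. Since
$\|F^{(t-1)}\|\le\Lambda|p_t|$, it follows that
\begin{equation}\label{conditioning}
|p_t|\ge\Lambda^{-2},\qquad \|F_{t-1}^{-1}\|\le2\Lambda^3|p_t|.
\end{equation}
So the inverse of a leading block exceeds the next pivot by at most a fixed
power of $\Lambda$, however large that pivot is.

\subsection{Small denominators}
The next step lets the elimination assemble each entry from its binary digits.
Encoding a matrix in a larger one with restricted entries is an idea used by
Edelman and Urschel~\cite{EU24}. Say that a completely pivoted matrix has
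{\em slack} $\sigma$ if, at each step, every entry other than the pivot $p_t$
has absolute value at most $(1-\sigma)|p_t|$.

\begin{propo}\label{propo:digits}
Let $M$ be as in Corollary~\ref{coro:growth}. There is a completely pivoted
matrix $M'$ of order $\ell=m^3$, with slack $1/(2\ell)$, such that $|M'|\le1/4$,
the matrix $16\ell M'$ is integral, $\|M'^{-1}\|\le m^{O(1)}$, and some pivot has
absolute value at least $g(M)/500$.
\end{propo}

\begin{proof}
Let $D=\diag\bigl((1-1/m)^i\bigr)_{0\le i<m}$. Reduced matrices scale in the
same way as the matrix itself. Hence $DMD/4$ has slack $1/m$, and its pivots are
within a factor 30 of those of $M$. Its inverse has norm at most $m^7$, so its
pivots have absolute value at least $m^{-8}$.

Truncate its entries to multiples of $2^{-m^2}$, and call the result $\widetilde
M$. An entry of a reduced matrix is a minor divided by a leading principal
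minor. Before truncation the minors are at most $m!$, and the leading principal
minors at least $m^{-8m}$, in absolute value. Truncation changes a minor by at
most $m\cdot m!\,2^{-m^2}$. It therefore changes reduced entries by at most
$2^{-m^2+O(m\log m)}$. So $\widetilde M$ has slack $1/(2m)$, its pivots are
within a factor 60 of those of $M$, and $\|\widetilde M^{-1}\|\le2m^7$.

Write $\widetilde M=\sum_{s=0}^{d}2^{-s-2}B_s$, where $d=m^2-2$ and each entry of
$B_s$ is 0 or the sign of the corresponding entry of $\widetilde M$. Form the
matrix of order $\ell$
\[
\begin{bmatrix}
I&-\frac12I&&&\frac12B_0\\
&I&\ddots&&\frac12B_1\\
&&\ddots&-\frac12I&\vdots\\
&&&I&\frac12B_d\\
-\frac12I&0&\cdots&0&0
\end{bmatrix}.
\]
Its first $\ell-m$ diagonal steps alter only the last block row. Eliminating
block $s$ adds $2^{-s-2}B_s$ to the lower right block and, if $s<d$, places
$-2^{-s-2}I$ under block $s+1$. Entries of the last block row stay within
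$[-1/2,1/2]$, and the matrix left at the end is $\widetilde M$.

Multiply row $i$ by $2-i/\ell$ for $1\le i\le\ell-m$. This gives the first
$\ell-m$ steps slack $1/(2\ell)$ and does not change what they leave. Divide the
whole matrix by 8 to obtain $M'$. The bidiagonal part of the displayed matrix
has inverse of norm at most 2, so block inversion gives
$\|M'^{-1}\|\le m^{O(1)}$.
\end{proof}

\subsection{Guarding the pivots}
For a completely pivoted matrix $F$, define vectors of length $t-1$ by
\[
u_t=-F_{t-1}^{-1}\,(F_{1t},\ldots,F_{t-1,t})\tp,\qquad
w_t\tp=-(F_{t1},\ldots,F_{t,t-1})\,F_{t-1}^{-1}.
\]
Adding a vector $a$ to the first $t-1$ entries of row $t$ changes $p_t$ by
$a\cdot u_t$. The vector $w_t$ plays the same role for column $t$.

\begin{defin}
Let $N\ge2$ be a power of 2. A completely pivoted $N\times N$ matrix $F$ with
$|F|\le1$ is {\em $\Lambda$-guarded} if there is an integer $A\ge3N/4$ with
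$F_A=I$ such that the following hold.
\begin{enumerate}
\item[(G1)] The numbers $N$ and $\|F^{-1}\|$, and a common denominator of the
entries of $F$, are at most $\Lambda$.
\item[(G2)] For every $t$, all entries of $F^{(t-1)}$ have absolute value at
most $(1-1/\Lambda)|p_t|$, except for the pivot and the diagonal entries
$(i,i)$ with $t\le i\le A$.
\item[(G3)] Let $t>A$, and let $a\in[-4,0]^{t-1}$ have at least $N/4$ of its
first $A$ entries in $[-4,-2]$. Then $\sgn(p_t)\,a\cdot u_t$ and
$\sgn(p_t)\,a\cdot w_t$ are both at most $-4-|p_t|$.
\end{enumerate}
\end{defin}

\begin{propo}\label{propo:guard}
Let $M$ be as in Corollary~\ref{coro:growth}. There is an $m^{O(1)}$-guarded
matrix having a pivot of absolute value at least $g(M)/500$.
\end{propo}

\begin{proof}
Take $M'$ from Proposition~\ref{propo:digits}, and write
$M'=L\diag(\pi_i)\,U$ with $L$ and $U$ unit lower and upper triangular. Let
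$\bar u_i$ be column $i$ of $U^{-1}$, and $\bar w_i$ row $i$ of $L^{-1}$. Each has an
entry 1, and $|\pi_i|\le\ell\min(|\bar u_i|,|\bar w_i|)$.

Choose $\gamma$ uniformly from $\{1/(2\ell),2/(2\ell),\ldots,1\}^\ell$. For given
$i$, fix all its coordinates except one at which $\bar u_i$ is largest in
absolute value. At most one value of that coordinate gives
$|\gamma\cdot\bar u_i|<|\bar u_i|/(4\ell)$. By a union bound, and the same argument for
rows, there are vectors $\gamma,\gamma'$ with
\[
|\gamma\cdot\bar u_i|\ge\frac{|\bar u_i|}{4\ell},\qquad
|\gamma'\cdot\bar w_i|\ge\frac{|\bar w_i|}{4\ell}\qquad\text{for all }i.
\]
Negating row $i$ of $M'$ together with $\gamma'_i$ negates $\pi_i$ and
$\gamma'\cdot\bar w_i$. It leaves all other pivots and all the other inner products
unchanged. Similarly, negating column $i$ together with $\gamma_i$ negates just
$\pi_i$ and $\gamma\cdot\bar u_i$. We may therefore assume that $\gamma\cdot\bar u_i$
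and $\gamma'\cdot\bar w_i$ have the sign of $\pi_i$ for every $i$.

Let $\eta=1/(1000\ell^2)$, let $N$ be a power of 2 between $10^5\ell^4$ and
$2\cdot10^5\ell^4$, and let $A=N-\ell$. With $\mathbf j$ the all 1 vector of
length $A$, put
\[
F=\begin{bmatrix}I_A&0\\-\eta\gamma'\mathbf j\tp&I\end{bmatrix}
\begin{bmatrix}I_A&0\\0&M'\end{bmatrix}
\begin{bmatrix}I_A&-\eta\mathbf j\gamma\tp\\0&I\end{bmatrix}.
\]
Condition (G1) is clear. After $t\le A$ steps the lower right block is
$M'+(A-t)\eta^2\gamma'\gamma\tp$. Its entries are at most $1/4+1/5$ in absolute
value. After $A$ steps it is $M'$. This proves (G2).

Let $t=A+i$. The first $A$ entries of $u_t$ all equal $\eta\,\gamma\cdot\bar u_i$,
and the others are entries of $\bar u_i$. For $a$ as in (G3),
\[
\sgn(p_t)\,a\cdot u_t\le-\frac N2\cdot\frac{\eta|\bar u_i|}{4\ell}+4\ell|\bar u_i|
\le-8\ell|\bar u_i|\le-4-|p_t|.
\]
The argument for $w_t$ is the same.
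\end{proof}

\section{Application to the growth factor}\label{sect:application}

\begin{propo}\label{propo:simulate}
Let $F$ be $\Lambda$-guarded, with pivots $p_1,\ldots,p_N$, where $\Lambda$ is
sufficiently large. There are a number $\lambda\ge1$ and a Sylvester matrix of
order at most $\Lambda^{102}$ that has a sequence of legal pivots ending with
$\pm\lambda p_1,\ldots,\pm\lambda p_N$.
\end{propo}

\begin{proof}
Let $Q$ be a power of 2 between $\Lambda^{20}$ and $2\Lambda^{20}$, so that
$2NQ^5\le\Lambda^{102}$. By (G1) there is an integer $\lambda$ between
$Q/(26N^2)$ and $Q/(13N^2)$ for which $\lambda F/N$ is integral. For large
$\Lambda$ we have
\begin{equation}\label{scale}
\lambda\ge32\Lambda^5\nu.
\end{equation}
Apply Propositions~\ref{propo:legal} and~\ref{propo:plant}. The submatrix of $Z$
on the rows $R_i$ and columns $C_j$ is exactly $\lambda F$. Negating columns does
not affect legality, so it suffices to show that
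$(R_1,C_1),\ldots,(R_N,C_N)$ are legal pivot positions in $Z$.

Suppose that the first $t-1$ of them have been used. Take any row $R$ and column
$C$, of types $i$ and $j$, and put
\[
a=\bigl(E(R,C_s)\bigr)_{s<t},\qquad a'=\bigl(E(R_s,C)\bigr)_{s<t}.
\]
Let $f$ and $f'$ be the vectors formed by the first $t-1$ entries of row $i$ and
column $j$ of $F$. By~(\ref{reduced}),
\[
Z^{(t-1)}(R,C)=\kappa(R)\kappa(C)\,\lambda F^{(t-1)}(i,j)+\Theta,
\]
where
\[
\Theta=E(R,C)-\kappa(C)\,a\tp F_{t-1}^{-1}f'-\kappa(R)\,f\tp F_{t-1}^{-1}a'
-\lambda^{-1}a\tp F_{t-1}^{-1}a'.
\]
From $|E|\le\nu$, (\ref{conditioning}), and (\ref{scale}) we get
\begin{equation}\label{small}
|\Theta|\le\nu+3\nu N\|F_{t-1}^{-1}\|\le7\nu\Lambda^4|p_t|
\le\lambda|p_t|/\Lambda.
\end{equation}
By (G2), the entry is therefore at most $\lambda|p_t|$ in absolute value, except
possibly when $R$ and $C$ have weight 1, $i=j$, and either $t\le i\le A$ or
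$i=t>A$. In these two cases the entry is $\lambda p_t+\Theta$. In view
of~(\ref{small}), it remains only to prove that $\sgn(p_t)\,\Theta\le0$.

If $t\le i\le A$, then $p_t=1$, $F_{t-1}=I$, and $f=f'=0$. Hence
$\Theta=E(R,C)-\lambda^{-1}a\cdot a'$. All the errors involved are nonpositive,
so $\Theta\le0$.

If $i=t>A$, then
\[
\Theta=E(R,C)+a\cdot u_t+a'\cdot w_t-\lambda^{-1}a\tp F_{t-1}^{-1}a'.
\]
When $R$ and $C$ are both clean, every term is zero. If $R$ is not clean, then at
least $N/2-(N-A)\ge N/4$ of the first $A$ entries of $a$ lie in $[-4,-2]$, and
(G3) applies to $a$. The same is true of $C$ and $a'$. So, unless both are clean,
\[
\sgn(p_t)\,(a\cdot u_t+a'\cdot w_t)\le-4-|p_t|.
\]
On the other hand $|E(R,C)|\le4$, and the last term of $\Theta$ has absolute
value at most $32\Lambda^4|p_t|/\lambda\le|p_t|$. Thus $\sgn(p_t)\,\Theta\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
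Combine Corollary~\ref{coro:growth} with Propositions~\ref{propo:guard}
and~\ref{propo:simulate}. There is a constant $C$ such that, for all large $j$,
some $S_{k'}$ with $k'\le Cj$ has a legal sequence containing a pivot of absolute
value at least $2^{j(j-1)/7}/500$. Continue this sequence to the end. The first
pivot is $\pm1$, so we obtain a completely pivoted permutation of $S_{k'}$ with
at least this growth factor.

To reach larger orders we use an observation of Tornheim (see~\cite{DP88}). If
$H$ is completely pivoted, replace each entry $h$ by the block $hS_1$. After $2t$
steps the reduced matrix is $H^{(t)}\otimes S_1$, and the next two pivots are
$p_{t+1}$ and $-2p_{t+1}$. The first is clearly legal. So is the second, because
a legal step at most doubles the largest entry. Thus $H\otimes S_1$ is
completely pivoted, with twice the growth factor. If $H$ is a permutation of
$S_{k'}$, then $H\otimes S_1$ is a permutation of $S_{k'+1}$. Given $k$, take
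$j=\lfloor k/C\rfloor$.
\end{proof}

The choice among ties can be enforced by an arbitrarily small change of scale.

\begin{coro}
For every sufficiently large $k$ there are diagonal matrices $D_1$ and $D_2$,
arbitrarily close to the identity, such that complete pivoting on $D_1S_kD_2$
meets no ties and has growth factor at least $2^{ck^2-1}$.
\end{coro}

\begin{proof}
In the ordering given by Theorem~\ref{theo:main}, multiply row $t$ and column $t$
by $(1-\epsilon)^t$ for every $t$. The reduced matrices are scaled in the same
way, so each pivot becomes the unique entry of largest absolute value. Now take
$\epsilon>0$ small.
\end{proof}

\begin{rema}
The matrix $2^{-k/2}S_k$ is orthogonal. Theorem~\ref{theo:main} therefore shows
that a condition number of 1 does not prevent growth $n^{\Theta(\log n)}$ under
complete pivoting.
\end{rema}

\end{document}
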